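\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\U{{\bf U}}
\def\F{{\bf F}}
\def\A{{\cal A}}
\def\hb{\hfill$\Box$}

\title{Infinitely many subharmonics of\\ asymptotically linear Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We consider time-periodic Hamiltonian systems on $\R^{2n}$ which are asymptotically linear and non-resonant at infinity. If the one-periodic solutions are non-degenerate and there is more than one of them, we show that the system has infinitely many subharmonics. If the system is linear outside a compact set, or hyperbolic at infinity, we obtain infinitely many periodic solutions in the degenerate case too, the one-periodic solutions being counted with homological multiplicity. This proves a conjecture of Abbondandolo in these cases, in every dimension and without a twist condition.}
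\end{abstract}

\section{Introduction and main results}

Let $J$ be the standard symplectic matrix on $\R^{2n}$. We study the system
\begin{equation}\label{sys}
\dot x=J\nabla H(t,x),\qquad H(t,z)=\tfrac12B(t)z\cdot z+h(t,z),
\end{equation}
where $B(t)$ is symmetric, and $B$ and $h$ are of class $C^2$ and $1$-periodic in $t$. Let $\gamma_\infty$ be the fundamental solution of $\dot x=JB(t)x$, and put $A=\gamma_\infty(1)$. The system is {\it asymptotically linear} if $\nabla h(t,z)=o(|z|)$ as $|z|\to\infty$, uniformly in $t$, and {\it linear at infinity} if $h$ vanishes for large $|z|$. It is {\it non-resonant at infinity} if $1$ is not an eigenvalue of $A$, and {\it hyperbolic at infinity} if $A$ has no eigenvalue on the unit circle $\U$. A {\it periodic solution} always has an integer period. The least positive integer period is its {\it order}, and a solution of order greater than one is a {\it subharmonic}.

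For a $1$-periodic solution $x$, let $\gamma_x$ be the fundamental solution of the system linearized along $x$. Then $x$ is {\it non-degenerate} if $1$ is not an eigenvalue of $\gamma_x(1)$. Fix a field $\F$. The {\it multiplicity} $m(x)$ of an isolated solution $x$ is the total dimension of its critical groups over $\F$, which are recalled in Section 2. They are the variational form of local Floer homology. A non-degenerate solution has $m(x)=1$.

Amann and Zehnder \cite{AmZ} and Conley and Zehnder \cite{CoZ} showed that an asymptotically linear system which is non-resonant at infinity has a $1$-periodic solution. Linear systems show that it may have no other periodic solution. For $n=1$, additional solutions produce infinitely many subharmonics, by the theorems of Poincar\'e--Birkhoff and Franks (cf. \cite{Fra}, \cite{Abb1}). Abbondandolo \cite{Abb2} conjectured that the same happens in all dimensions. Following G\"urel \cite{Gur}, we take the conjecture in its homological form.

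\medskip

{\bf Conjecture.} {\it Let (\ref{sys}) be asymptotically linear and non-resonant at infinity. If it has more than one $1$-periodic solution, counted with multiplicity, then it has infinitely many periodic solutions.}

\medskip

This is the analogue on $\R^{2n}$ of the Hofer--Zehnder conjecture \cite{HoZ}. Shelukhin \cite{She} proved the homological form of the latter for complex projective spaces and other closed manifolds with semisimple quantum homology. Further cases appear in \cite{BSWX}, and versions for Reeb flows in \cite{CGG}. These results concern compact phase spaces.

For $n\ge2$, the results on (\ref{sys}) known to us assume a {\it twist condition}: some solution with $m(x)>0$ has mean index different from that of $\gamma_\infty$. They also restrict the behavior at infinity. G\"urel \cite{Gur} treated a class of systems which are both linear and hyperbolic at infinity. Masci \cite{Mas} treated unitary $A$ with a rapidly decaying nonlinearity, and Li \cite{Li} treated systems which are linear at infinity.

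Our first theorem proves the conjecture when the $1$-periodic solutions are non-degenerate. Nothing further is assumed about $A$, the decay of $h$, the indices or the iterated solutions.

\medskip

{\bf Theorem 1.1.} {\it Let (\ref{sys}) be asymptotically linear and non-resonant at infinity. Suppose that all its $1$-periodic solutions are non-degenerate and that their number $q$, which is then finite, is at least two. Then there is a set of positive lower density in the primes such that, for each $p$ in this set, (\ref{sys}) has a subharmonic of order $p^l$ for some $1\le l\le q-1$.}

\medskip

The second theorem allows arbitrary degeneracy.

\medskip

{\bf Theorem 1.2.} {\it Let (\ref{sys}) be asymptotically linear and non-resonant at infinity. Suppose that it is linear at infinity or hyperbolic at infinity. Then either it has infinitely many periodic solutions, or $\sum_x m(x)=1$, where $x$ runs over the $1$-periodic solutions.}

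\medskip

Under the twist condition, the sum of the multiplicities exceeds one for every large prime period. So Theorem 1.2, applied to that period, contains the infinitude statements of \cite{Gur} and \cite{Li}, although not their information on prime orders. We do not prove the conjecture in the remaining case, in which three things occur together: some $1$-periodic solution is degenerate, $A$ has an eigenvalue on $\U$, and $h$ does not have compact support.

The proof of Theorem 1.1 in Section 3 starts from an idea of Duan \cite{Dua}. To find two elliptic closed geodesics on Finsler spheres, he applies the common index jump theorem of Long and Zhu \cite{LoZ} at two jumps with opposite rotation angles, and uses the symmetry between the resulting indices. We arrange that opposite jumps occur at successive powers of one prime. Smith theory then gives a pair of solutions which cancel in homology at two successive powers, while the symmetry reverses the sign of their index difference. Smith theory in action windows was used for related problems in \cite{ShZ}, \cite{She} and \cite{All}, and together with index recurrence in \cite{CGG}. Unlike \cite{She}, \cite{All} and \cite{CGG}, we need no bound on the boundary depth.

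Theorem 1.2 is proved in Section 4. Along a sequence of common jumps, we deform a product of $N$ copies of the $k$-periodic problem into the $Nk$-periodic problem, with a small change in mean action. The idea of mixing long iterates of different orbits goes back to Bangert and Klingenberg \cite{BaK}.

We write $\{a\}$ for the fractional part of $a\in\R$, $\|a\|$ for its distance to $\Z$, and $\sigma(M)$ for the spectrum of a matrix $M$. For a function $f$ we put $f^c=\{f\le c\}$. Primes and gradients of Hamiltonians refer to the space variable.

\section{Index iteration theory and the saddle point reduction}

For a path $\gamma:[0,1]\to{\rm Sp}(2n)$ with $\gamma(0)=I$, let $i(\gamma)$ be its Maslov-type index, $\gamma^k$ its $k$-th iterate, and $\hat i(\gamma)=\lim i(\gamma^k)/k$ its mean index. We need the non-degenerate case of Long's iteration formula, and a theorem on primes.

\medskip

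{\bf Theorem 2.1.} (cf. Theorem 8.3.1 of \cite{Lon}) {\it Suppose $1\notin\sigma(\gamma(1))$. There are $\theta_1,\dots,\theta_r\in(0,1)$, with $r\le n$ and $e^{2\pi\sqrt{-1}\theta_j}\in\sigma(\gamma(1))$, such that
\begin{equation}\label{iter}
i(\gamma^k)=k\,\hat i(\gamma)+\sum_{j=1}^r\big(1-2\{k\theta_j\}\big)
\end{equation}
whenever $1\notin\sigma(\gamma(1)^k)$.}

\medskip

{\bf Theorem 2.2.} (Vinogradov; Rhin \cite{Rhi}) {\it Let $P$ be a real polynomial with an irrational coefficient other than the constant term. Then $P(p)$ is uniformly distributed modulo one as $p$ runs through the primes.}

\medskip

The next lemma is the form in which we use the symmetry of opposite index jumps.

\medskip

{\bf Lemma 2.3.} {\it Let finitely many paths $\gamma_j$ with $1\notin\sigma(\gamma_j(1))$ and an integer $L\ge1$ be given. There is a set ${\cal P}$ of positive lower density in the primes such that the following hold for $p\in{\cal P}$ and $0\le l\le L$.

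(i) $1\notin\sigma(\gamma_j(1)^{p^l})$ for every $j$.

(ii) If $\hat i(\gamma_a)=\hat i(\gamma_b)$, then $i(\gamma_b^{p^l})-i(\gamma_a^{p^l})=(-1)^l\big(i(\gamma_b)-i(\gamma_a)\big)$.

(iii) If $\hat i(\gamma_a)\ne\hat i(\gamma_b)$ and $l\ge1$, then $|i(\gamma_b^{p^l})-i(\gamma_a^{p^l})|\ge2$.}

\medskip

{\bf Proof.} Let $\Theta$ be the set of $\theta\in(0,1)$ such that $e^{2\pi\sqrt{-1}\theta}$ is an eigenvalue of some $\gamma_j(1)$. Fix $0<\delta<1/(4n)$ with $\delta<\|\theta\|$ for all $\theta\in\Theta$. We first show that the primes satisfying
\begin{equation}\label{jump}
\|p^l\theta-(-1)^l\theta\|<\delta,\qquad\forall\ \theta\in\Theta,\quad 1\le l\le L,
\end{equation}
have positive lower density.

The subgroup of $\R/\Q$ generated by $\Theta$ is free. Hence there are $Q\in\N$ and real numbers $\alpha_1,\dots,\alpha_s$, rationally independent together with $1$, such that $\Theta\subset Q^{-1}\Z+\sum_j\Z\alpha_j$. By Dirichlet's theorem the primes $p\equiv-1\pmod Q$ have positive density. The indicator function of this progression is a linear combination of the functions $e^{2\pi\sqrt{-1}\nu p/Q}$ with $\nu\in\Z$. Apply Theorem 2.2 to the polynomials $\nu p/Q+\sum_{l,j}c_{lj}\alpha_jp^l$, where the integers $c_{lj}$ are not all zero. By Weyl's criterion, the vectors $(p^l\alpha_j)_{l,j}$ are uniformly distributed in $(\R/\Z)^{Ls}$ along the primes of the progression. Those primes for which this vector is close enough to $((-1)^l\alpha_j)_{l,j}$ satisfy (\ref{jump}).

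Now (\ref{jump}) gives $p^l\theta\notin\Z$, which is (i). It also shows that $\{p^l\theta\}$ is within $\delta$ of $\theta$ for even $l$, and of $1-\theta$ for odd $l$. So (\ref{iter}) yields
$$\big|i(\gamma_j^{p^l})-p^l\,\hat i(\gamma_j)-(-1)^l\big(i(\gamma_j)-\hat i(\gamma_j)\big)\big|\le2n\delta .$$
The two sides of (ii) are thus integers which differ by at most $4n\delta<1$, and they are equal. By (\ref{iter}), (iii) holds after removing finitely many primes. \hb

\medskip

We turn to the variational setting. Let $H$ be a $C^2$ Hamiltonian which is $k$-periodic in $t$ and has bounded Hessian $H''$. The $k$-periodic solutions are the critical points of the {\it mean action}
$$\A(x)=\frac1k\int_0^k\Big(\tfrac12(-J\dot x)\cdot x-H(t,x)\Big)dt$$
on $W^{1/2,2}(\R/k\Z,\R^{2n})$. We use the inner product $\frac1k\int_0^kx\cdot y\,dt$. Fix a large $K\notin2\pi\Q$, and let $E$, $E^+$, $E^-$ be the spectral subspaces of $-J\frac d{dt}$ for $[-K,K]$, $(K,\infty)$ and $(-\infty,-K)$. The space $E$ is finite dimensional.

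\medskip

{\bf Theorem 2.4.} (cf. \cite{AmZ}, \cite{CoZ}, and Chapters 4 and 6 of \cite{Lon}) {\it For $z\in E$, the functional $\A$ has a unique saddle point $x(z)$ on $z+E^++E^-$. As an element of $L^2$, it is the fixed point of a uniform contraction and is Lipschitz in $z$. The reduced function
\begin{equation}\label{minmax}
f(z)=\A(x(z))=\min_{w^+\in E^+}\ \max_{w^-\in E^-}\A(z+w^++w^-)
\end{equation}
is of class $C^2$, and $\nabla f(z)=-J\dot x-\nabla H(t,x)$ with $x=x(z)$. The critical points of $f$ correspond bijectively to the $k$-periodic solutions. If $\gamma:[0,k]\to{\rm Sp}(2n)$ is the linearized flow along such a solution, then the Morse index is $\frac12\dim E+i(\gamma)$ and the nullity is $\dim\ker(\gamma(k)-I)$.}

\medskip

We identify solutions with critical points, and use the same $K$ for all Hamiltonians that are being compared. By (\ref{minmax}), the reduced functions of $H$ and $\tilde H$ satisfy
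\begin{equation}\label{lip}
|f-\tilde f|\le\frac1k\int_0^k\sup_z|H(t,z)-\tilde H(t,z)|\,dt .
\end{equation}
For a family $H+\sigma H_1$, where $H_1$ has bounded Hessian, the saddle point $x_\sigma(z)$ is continuous in $\sigma$, and (\ref{minmax}) gives
\begin{equation}\label{der}
\partial_\sigma f_\sigma(z)=-\frac1k\int_0^kH_1(t,x_\sigma(z)(t))\,dt .
\end{equation}

If $H$ has period $k'$ dividing $k$, then $f$ is invariant under the time shift by $k'$. By uniqueness of the saddle point, the restriction of $f$ to the fixed subspace is the reduced function for the period $k'$.

The {\it critical groups} of an isolated solution $x$ with $f(x)=c$ are $H_*(f^c,f^c\setminus\{x\};\F)$. By the shifting theorem of Gromoll and Meyer (cf. \cite{GrM}, and Section I.5 of \cite{Cha} for $C^2$ functions), they do not depend on $K$, up to a shift of degree. By the same theorem and the preceding paragraph, they change only by a shift when a $1$-periodic solution $x$ is regarded as $k$-periodic, provided that
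\begin{equation}\label{adm}
\ker(\gamma_x(1)^k-I)=\ker(\gamma_x(1)-I).
\end{equation}
They depend only on $H$ near $x$. So for the general system (\ref{sys}) they are defined by cutting off $h$ far from $x$.

\medskip

{\bf Lemma 2.5.} {\it Let $H$ be the sum of a $k$-periodic quadratic form and a $k$-periodic function which is bounded together with its gradient and Hessian. Suppose that the linear part has no non-zero $k$-periodic solution. Then there are $c_0,C>0$ with
\begin{equation}\label{ps}
|\nabla f(z)|\ge c_0|z|-C,\qquad\forall\ z\in E .
\end{equation}
If $(a,b)$ contains all critical values of $f$, then $\dim H_*(f^b,f^a)=1$ over every field.}

\medskip

{\bf Proof.} The linear part of $x\mapsto-J\dot x-\nabla H(t,x)$ has a bounded inverse on $L^2$, and the remainder is bounded. Since $|x(z)|_{L^2}\ge|z|$, we obtain (\ref{ps}). In particular, $f$ satisfies the Palais--Smale condition.

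The reduced function $f_\infty$ of the quadratic part is a non-degenerate quadratic form, and $|f-f_\infty|\le C_1$ by (\ref{lip}). For large $T$ consider the inclusions
$$(f^T,f^{-T-3C_1})\subset(f_\infty^{T+C_1},f_\infty^{-T-2C_1})\subset(f^{T+2C_1},f^{-T-C_1})\subset(f_\infty^{T+3C_1},f_\infty^{-T}).$$
The composite of any two consecutive ones is a homology isomorphism, so the middle one is also. The pairs for $f_\infty$ have one-dimensional homology. \hb

\medskip

{\bf Lemma 2.6.} {\it Let (\ref{sys}) be asymptotically linear. Put $h_R(t,z)=\beta(|z|/R)h(t,z)$, where $\beta$ is smooth, equal to $1$ on $[0,1]$ and equal to $0$ on $[2,\infty)$.

(i) If $1\notin\sigma(A^k)$ and $R$ is large, then the systems with $h$ and with $h_R$ have the same $k$-periodic solutions, and these lie in $\{|z|<R\}$.

(ii) If $\sigma(A)\cap\U=\emptyset$, one $R$ serves for all $k$.}

\medskip

{\bf Proof.} We have $h=o(|z|^2)$. Hence for each $\epsilon>0$ there is $C_\epsilon$, independent of $R\ge1$, such that $|\nabla h|$ and $|\nabla h_R|$ are at most $\epsilon|z|+C_\epsilon$. The $k$-periodic solution of $\dot x=JB(t)x+\xi(t)$ satisfies $\sup|x|\le C(k)\sup|\xi|$. Taking $\epsilon=1/(2C(k))$, we obtain a bound, independent of $R$, for the $k$-periodic solutions of both systems. In case (ii), exponential dichotomy gives a constant $C(k)$ independent of $k$. \hb

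\medskip

Finally, we recall the Smith inequality (cf. Theorem III.7.9 of \cite{Bre}). Let $\Z/p$ act linearly on a Euclidean space, and let $Y\subset X$ be invariant closed submanifolds with boundary. Suppose that the fixed sets $Y_0\subset X_0$ are also submanifolds with boundary and that $H_*(X,Y;\F_p)$ is finite dimensional. Then
\begin{equation}\label{smith}
\dim H_*(X_0,Y_0;\F_p)\le\dim H_*(X,Y;\F_p).
\end{equation}

\section{Proof of Theorem 1.1}

The $1$-periodic solutions are isolated, and they are bounded by Lemma 2.6. So they form a finite set $\{x_1,\dots,x_q\}$. Write $\gamma_j=\gamma_{x_j}$. Apply Lemma 2.3 to $\gamma_1,\dots,\gamma_q,\gamma_\infty$ with $L=q-1$, and fix $p\in{\cal P}$. We argue by contradiction from the following assumption.

\medskip

{\bf (NS)} {\it Every $p^{q-1}$-periodic solution of (\ref{sys}) is one of $x_1,\dots,x_q$.}

\medskip

By Lemmas 2.3(i) and 2.6(i), we may suppose that $h$ has compact support. Let $f:E\to\R$ be the reduced function for the period $p^{q-1}$. For $0\le l\le q-1$, let $E_l\subset E$ consist of the $p^l$-periodic loops, and put $f_l=f|_{E_l}$. By (NS), the critical points of each $f_l$ are exactly $x_1,\dots,x_q\in E_0$. They are non-degenerate by Lemma 2.3(i), and their Morse indices are
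\begin{equation}\label{morse}
m_l(x_j)=\tfrac12\dim E_l+i(\gamma_j^{p^l}).
\end{equation}

We first separate the critical values. Take radial bump functions with disjoint supports, centered at the $x_j$ and constant near their centers. They are invariant under integer time shifts, which act orthogonally and fix the centers. Adding suitable small multiples of them to $f$ makes the values $f(x_j)$ distinct. This changes neither the critical points of any $f_l$, nor their indices, nor the conclusions of Lemma 2.5. After renumbering, choose real numbers
$$c_0<f(x_1)<c_1<f(x_2)<\cdots<f(x_q)<c_q .$$
All homology in this section has coefficients in $\F_p$. For $1\le a\le b\le q$ define
$$B_l(a,b)=\dim H_*\big(f_l^{c_b},f_l^{c_{a-1}}\big).$$
The Morse inequalities give $B_l(a,b)\le b-a+1$, with equality if $a=b$. We call the interval $[a,b]$ {\it deficient at level $l$} if the inequality is strict.

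\medskip

{\bf Claim 1:} {\it The interval $[1,q]$ is deficient at every level. An interval which is deficient at level $l+1$ is deficient at level $l$.}

\medskip

Lemma 2.5 gives $B_l(1,q)=1<q$. The time shift by $p^l$ generates an action of $\Z/p$ on $E_{l+1}$ which preserves $f_{l+1}$ and has fixed space $E_l$. The $c_j$ are regular values of both $f_l$ and $f_{l+1}$. So (\ref{smith}) gives $B_l(a,b)\le B_{l+1}(a,b)$, and Claim 1 follows.

\medskip

{\bf Claim 2:} {\it If $[a,b]$ is a shortest deficient interval at level $l$, then}
\begin{equation}\label{one}
i(\gamma_b^{p^l})-i(\gamma_a^{p^l})=1 .
\end{equation}

Let $P(s)$ be the Poincar\'e polynomial of $(f_l^{c_b},f_l^{c_{a-1}})$. Put $m_j=m_l(x_j)$ and $M(s)=\sum_{j=a}^bs^{m_j}$. The interval $[a,b-1]$ is not deficient, so the Poincar\'e polynomial of its pair is $M(s)-s^{m_b}$. In the exact sequence of the triple $(f_l^{c_b},f_l^{c_{b-1}},f_l^{c_{a-1}})$, the connecting map has one-dimensional domain, in degree $m_b$. This map is non-zero because $[a,b]$ is deficient. Hence
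$$M(s)-P(s)=s^{m_b}+s^{m_b-1}.$$
The interval $[a+1,b]$ is not deficient either. For the triple $(f_l^{c_b},f_l^{c_a},f_l^{c_{a-1}})$, the connecting map has one-dimensional target, in degree $m_a$, and is again non-zero. Hence
$$M(s)-P(s)=s^{m_a+1}+s^{m_a}.$$
Thus $m_b=m_a+1$, and (\ref{morse}) gives Claim 2.

\medskip

{\bf Claim 3:} {\it For some $0\le l\le q-2$, one and the same interval $[a,b]$ is a shortest deficient interval at both levels $l$ and $l+1$.}

\medskip

Let $d_l$ be the least value of $b-a$ over the intervals deficient at level $l$. By Claim 1 it is well defined, and
$$1\le d_0\le d_1\le\cdots\le d_{q-1}\le q-1 .$$
Hence $d_l=d_{l+1}$ for some $l$. A shortest deficient interval at level $l+1$ is deficient at level $l$ by Claim 1, and its length is $d_l$. This proves Claim 3.

\medskip

By Claims 2 and 3, the equality (\ref{one}) holds for the same $a,b$ at the levels $l$ and $l+1$. Since it holds at level $l+1\ge1$, Lemma 2.3(iii) gives $\hat i(\gamma_a)=\hat i(\gamma_b)$. By Lemma 2.3(ii), the left side of (\ref{one}) then has opposite signs at the two levels, a contradiction.

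So (NS) is false, and there is a solution whose order divides $p^{q-1}$ and exceeds one. Theorem 1.1 is proved. \hb

\section{Proof of Theorem 1.2}

By Lemma 2.6(ii), it is enough to treat compactly supported $h$. We make the following assumption.

\medskip

{\bf (FP)} {\it The system (\ref{sys}) has only finitely many periodic solutions.}

\medskip

Let $S$ be the finite set of their mean actions. We shall show that all $1$-periodic solutions with $m(x)>0$ have the same action. Then only one critical level contributes to the homology in Lemma 2.5, so that homology is the direct sum of the critical groups. This gives $\sum_xm(x)=1$.

Suppose then that $x$ and $y$ are $1$-periodic, that $m(x),m(y)>0$, and that $\A(x)\ne\A(y)$. Fix an odd prime $N$ so large that $1\notin\sigma(A^N)$ and
$$c:=(N-1)\A(x)+\A(y)\notin NS=\{Ns\mid s\in S\}.$$
This is possible because $c/N$ tends to $\A(x)$ and never equals it. Let $S_N\supset NS$ be the finite set of sums of $N$ elements of $S$. Fix $\epsilon>0$ and $0<\eta<1/4$ such that
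\begin{equation}\label{eps}
S_N\cap[c-4\epsilon,c+4\epsilon]=\{c\},\qquad 8\eta N\sup|h|<\epsilon/2 .
\end{equation}
By simultaneous Diophantine approximation, there is a sequence of integers $k\to\infty$ along which
\begin{equation}\label{rec}
\lambda^k\to\lambda,\qquad\forall\ \lambda\in\U\cap\big(\sigma(A)\cup\sigma(\gamma_x(1))\cup\sigma(\gamma_y(1))\big).
\end{equation}
From now on $k$ is a large member of this sequence. In particular, (\ref{adm}) holds for $x$ and $y$.

We work on $\R^{2nN}=\R^{2n}\otimes\R^N$, with points $z=(z_1,\dots,z_N)$. Let $\Pi$ be the matrix of the cyclic permutation of $\R^N$.

\medskip

{\bf Claim 4:} {\it There is a real Hamiltonian matrix $X$ with $e^X=I\otimes\Pi$ which has the following form. For each generalized eigenspace $V_\lambda\subset\C^{2n}$ of $A$, it acts on $V_\lambda\otimes\C^N$ as $I\otimes X_\lambda$, where $X_\lambda$ is skew-Hermitian and}
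\begin{equation}\label{nonres}
1\notin\sigma(\lambda e^{\sigma X_\lambda}),\qquad\forall\ \sigma\in[0,1].
\end{equation}

Let $\lambda\in\U$ with $\lambda^N\ne1$. Let $\log_\lambda$ be the continuous branch of the logarithm on $\U\setminus\{\bar\lambda\}$ which vanishes at $1$. The eigenvalues of $\Pi$ are $N$-th roots of unity, so $\log_\lambda\Pi$ is defined. For $\lambda\in\sigma(A)$ put
$$X_\lambda=\log_\lambda\Pi\quad\mbox{if }|\lambda|=1,\qquad X_\lambda=\log_{-1}\Pi\quad\mbox{if }|\lambda|\ne1 .$$
The range of $\log_\lambda$ is an interval containing $0$. This gives (\ref{nonres}) when $|\lambda|=1$, and (\ref{nonres}) is clear otherwise. Since $\overline{X_\lambda}=X_{\bar\lambda}$, the matrix $X$ is real. The symplectic form pairs $V_\lambda$ only with $V_{1/\lambda}$, and $X_\lambda^T=-X_{1/\lambda}$. So $X$ is Hamiltonian, which proves Claim 4.

\medskip

Let $G$ be the quadratic form with $J\nabla G(z)=Xz$, and put $\Phi(t)=\gamma_\infty(t)\otimes I$. Choose a smooth function $\rho:[0,k]\to[0,1]$ which equals $0$ near $0$ and equals $1$ on $[1,k]$. Choose a smooth function $\chi:[0,k]\to[0,1]$ which vanishes outside $[\eta k,k-\eta k]$ and equals $1$ on $[2\eta k,k-2\eta k]$. Define
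\begin{gather*}
{\cal Q}(t,z)=\sum_j\tfrac12B(t)z_j\cdot z_j,\qquad {\bf h}(t,z)=\sum_jh(t,z_j),\\
{\cal G}(t,z)=\dot\rho(t)\,G(\Phi(t)^{-1}z),\qquad \Gamma(t)=\Phi(t)e^{\rho(t)X}\Phi(t)^{-1}.
\end{gather*}
Note that $\Gamma(t)=I$ near $t=0$, and that $\Gamma(t)=I\otimes\Pi$ for $t\ge1$. The latter matrix leaves ${\bf h}$ invariant. So the following are $k$-periodic $C^2$ Hamiltonians with bounded Hessians:
\begin{align*}
F_-&={\cal Q}+{\bf h},\\
F_\sigma&={\cal Q}+\sigma{\cal G}+\chi{\bf h},\qquad 0\le\sigma\le1,\\
F_+&={\cal Q}+{\cal G}+{\bf h}(t,\Gamma(t)^{-1}z).
\end{align*}
Let $g_-,g_\sigma,g_+$ be their reduced functions on a common space $E$. The linear part of $F_\sigma$ has fundamental solution $\Phi(t)e^{\sigma\rho(t)X}$, and hence monodromy $(A^k\otimes I)e^{\sigma X}$. By (\ref{rec}) and (\ref{nonres}), $1$ is not an eigenvalue of this matrix. Thus (\ref{ps}) holds for $g_\pm$, and for $g_\sigma$ uniformly in $\sigma$ when $k$ is fixed. By (\ref{lip}) and (\ref{eps}),
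\begin{equation}\label{ends}
\sup|g_--g_0|+\sup|g_+-g_1|\le8\eta N\sup|h|<\epsilon/2 .
\end{equation}

{\bf Claim 5:} {\it The function $g_+$ has no critical value in $[c-4\epsilon,c+4\epsilon]$. The map
\begin{equation}\label{iso}
H_*(g_-^{c+\epsilon},g_-^{c-3\epsilon};\F)\to H_*(g_-^{c+3\epsilon},g_-^{c-\epsilon};\F)
\end{equation}
is an isomorphism of non-zero spaces.}

\medskip

The function $g_-$ is the sum of $N$ copies, in separate variables, of the reduced function of (\ref{sys}) for the period $k$. It has finitely many critical points, and its critical values lie in $S_N$. The point $(x,\dots,x,y)$ lies on the level $c$. Its critical groups are non-zero by (\ref{adm}) and the K\"unneth formula (cf. Section I.5 of \cite{Cha}). By (\ref{eps}), both sides of (\ref{iso}) are the direct sum of the critical groups on the level $c$.

The substitution $z=\Gamma(t)w$ carries solutions $w$ of $F_-$ on $[0,k]$ to solutions $z$ of $F_+$. The condition $z(k)=z(0)$ becomes $(I\otimes\Pi)w(k)=w(0)$. So the components of $w$ join to form one $Nk$-periodic solution of (\ref{sys}).

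Along a solution of any Hamiltonian $F$, the integrand of the action is $\frac12\nabla F\cdot z-F$, to which quadratic terms do not contribute. For $F_+$ along $z$ it therefore equals $\frac12\nabla{\bf h}(t,w)\cdot w-{\bf h}(t,w)$, which is also the integrand for $F_-$ along $w$. Hence the critical values of $g_+$ lie in $NS$. Since $c\notin NS$, Claim 5 follows from (\ref{eps}).

\medskip

{\bf Claim 6:} {\it There is $C_*>0$, independent of $\sigma$ and of the large $k$ in our sequence, such that $|G(z(0))|\le C_*$ for every $k$-periodic solution $z$ of $F_\sigma$.}

\medskip

In this proof, constants may depend on $N$ and $\eta$, but not on $k$, $\sigma$ or $z$. Put $u=z(0)=z(k)$ and $v=e^{\sigma X}u$. Then $z_j(1)=Av_j$, and the components $z_j$ are uncoupled on $[1,k]$.

Fix a closed ball containing the support of every $h(t,\cdot)$. Call $j$ {\it free} if $z_j$ avoids this ball during $[\eta k,k-\eta k]$. A free component solves the linear system on $[1,k]$, so
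\begin{equation}\label{free}
u_j=A^kv_j .
\end{equation}
Any other component solves the linear system up to its first visit to the ball in $[\eta k,k-\eta k]$, and again after its last such visit. Rounding the two times, we find integers $T_j,T_j'\in[\eta k-1,k]$ with
\begin{equation}\label{visit}
|A^{T_j}v_j|+|A^{-T_j'}u_j|\le C .
\end{equation}

Decompose $\C^{2n}$ into Jordan blocks of $A$. The relations (\ref{free}), (\ref{visit}) and $v=e^{\sigma X}u$ hold separately in each block. Fix a block $V$, of dimension $d$ and eigenvalue $\lambda$, and denote the components in $V\otimes\C^N$ by $u^V$ and $v^V$. Since $e^{\sigma X_\lambda}$ is unitary, $|u^V|=|v^V|$.

If $|\lambda|>1$, then (\ref{free}) and (\ref{visit}) give $|v^V|\le o(1)(1+|u^V|)$ as $k\to\infty$. If $|\lambda|<1$, they give $|u^V|\le o(1)(1+|v^V|)$. In both cases $u^V$ is bounded.

Now let $|\lambda|=1$. Let $D$ be the nilpotent logarithm of the unipotent part of $A$. Identify $V$ with the polynomials in $s$ of degree less than $d$, in such a way that $D=d/ds$. Then $A^T$ acts by $P(s)\mapsto\lambda^TP(s+T)$. Rescale by putting
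$$P_j(s)=k^{-(d-1)/2}\,v_j^V(ks),\qquad Q_j(s)=k^{-(d-1)/2}\,u_j^V(ks).$$
We assert that the coefficients of these polynomials are bounded. Equivalently,
\begin{equation}\label{coef}
\mbox{the coefficient of $s^a$ in $u_j^V$ is }O(k^{(d-1)/2-a}).
\end{equation}

Let $r$ be the least integer with $2r\ge d$. If $j$ is not free, (\ref{visit}) shows that $P_j^{(a)}(T_j/k)$ and $Q_j^{(a)}(-T_j'/k)$ are $O(k^{a-(d-1)/2})$. In particular they are bounded for $a<r$.

Suppose that (\ref{coef}) fails along a sequence $k\to\infty$. Divide by the norm of $Q=(Q_j)$, and pass to a subsequence along which the set of free indices is constant and all the data converge. By (\ref{rec}), we obtain non-zero vectors $P$ and $Q$ of polynomials of degree less than $d$, with the following properties.

\smallskip

(a) $P=UQ$, where $U=e^{\sigma X_\lambda}$ for some $\sigma\in[0,1]$.

(b) If $j$ is free, then $Q_j(s)=\lambda P_j(s+1)$.

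(c) If $j$ is not free, there are $\tau_j,\tau_j'\in[\eta,1]$ such that $P_j$ vanishes to order at least $r$ at $\tau_j$, and $Q_j$ vanishes to order at least $r$ at $-\tau_j'$.

\smallskip

\noindent For a polynomial $R$ of degree less than $d$, put
$$W(R,s)={\rm Re}\sum_{a=0}^{r-1}(-1)^aR^{(r+a)}(s)\,\overline{R^{(r-1-a)}(s)} .$$
Since $R^{(2r)}=0$, its derivative telescopes to $\partial_sW=|R^{(r)}|^2$. By (b) and (c),
$$W(Q_j,0)-W(P_j,0)=\begin{cases}\displaystyle\int_0^1|P_j^{(r)}|^2ds,& j\mbox{ free},\\[3mm]
\displaystyle\int_{-\tau_j'}^0|Q_j^{(r)}|^2ds+\int_0^{\tau_j}|P_j^{(r)}|^2ds,& j\mbox{ not free}.\end{cases}$$
The sum of the left sides over $j$ is zero by (a), since $U$ is unitary. So all these integrals vanish.

If $j$ is not free, it follows that $P_j$ and $Q_j$ have degree less than $r$, and then they are zero by (c). Thus (b) holds for every $j$, and $P(s)=\lambda UP(s+1)$. The leading coefficient of $P$ is therefore a non-zero vector fixed by $\lambda U$. This contradicts (\ref{nonres}) and proves (\ref{coef}).

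It remains to estimate $G(u)$, which is $\pm\frac12\omega(u,Xu)$ for the standard symplectic form $\omega$. On each block, $X$ acts only on the factor $\C^N$, so $Xu$ obeys the same bounds as $u$. Blocks with eigenvalues off $\U$ pair only with each other, and their contribution is bounded.

Consider two blocks with eigenvalues on $\U$, of dimensions $d$ and $d'$, and monomials $s^a$ and $s^{a'}$ in them. The matrix $D$ is Hamiltonian, $s^a$ lies in the image of $D^{d-1-a}$, and $D^{a'+1}s^{a'}=0$. Hence the pairing of the two monomials vanishes unless $a+a'\ge d-1$. By symmetry it also vanishes unless $a+a'\ge d'-1$. By (\ref{coef}), each remaining term is $O(k^{(d+d'-2)/2-a-a'})=O(1)$. Claim 6 is proved.

\medskip

{\bf Claim 7:} {\it There is a homeomorphism $\psi$ of $E$ with $|g_1\circ\psi-g_0|\le2C_*/k$.}

\medskip

A solution of $F_\sigma$ satisfies $z(t)=\Phi(t)e^{\sigma\rho(t)X}z(0)$ on $[0,1]$, and $G$ is invariant under its own flow. So by (\ref{der}) and Claim 6, at each critical point of $g_\sigma$ we have
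$$|\partial_\sigma g_\sigma|=|G(z(0))|/k\le C_*/k .$$
By (\ref{ps}), the set $Z\subset[0,1]\times E$ of all these critical points is compact. Choose a smooth function $\xi:[0,1]\times E\to[0,1]$ which vanishes near $Z$ and equals $1$ outside a bounded neighborhood of $Z$ on which $|\partial_\sigma g_\sigma|\le2C_*/k$. Put
$$Y_\sigma=-\xi\,(\partial_\sigma g_\sigma)\,\frac{\nabla g_\sigma}{|\nabla g_\sigma|^2}.$$
This vector field is continuous, and locally Lipschitz on $E$. It grows at most linearly, because $\partial_\sigma g_\sigma$ grows at most quadratically and (\ref{ps}) holds. So its flow $\psi_\sigma$ exists for $0\le\sigma\le1$, and
$$\Big|\frac d{d\sigma}\,g_\sigma\circ\psi_\sigma\Big|=\big|(1-\xi)\,\partial_\sigma g_\sigma\big|\circ\psi_\sigma\le2C_*/k .$$
Claim 7 follows with $\psi=\psi_1$.

\medskip

Now take $k$ with $2C_*/k<\epsilon/2$, and put $g=g_+\circ\psi$. By (\ref{ends}) and Claim 7, $|g-g_-|<\epsilon$. Hence
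$$(g_-^{c+\epsilon},g_-^{c-3\epsilon})\subset(g^{c+2\epsilon},g^{c-2\epsilon})\subset(g_-^{c+3\epsilon},g_-^{c-\epsilon}).$$
The middle pair is homeomorphic to $(g_+^{c+2\epsilon},g_+^{c-2\epsilon})$, which has trivial homology by the first part of Claim 5. So the map (\ref{iso}) is zero, contrary to the second part.

Therefore $\A(x)=\A(y)$, and the proof of Theorem 1.2 is complete. \hb

\end{document}
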